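\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\F{{\mathbb F}}
\def\gr{\mathrm{gr}\,}
\def\im{\mathrm{im}\,}

\begin{document}
\title{Large powerful subgroups in finite $p$-groups of given rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite $p$-group of rank $r$. Lubotzky and Mann proved in 1987 that $G$ has a characteristic powerful subgroup of index $p^{O(r\log r)}$.

We remove the logarithm: the index can be taken to be at most $p^{Cr}$, where $C$ is an absolute constant. This is best possible apart from the value of $C$. We also show that a $p$-subgroup of $\mathrm{GL}_m(\F_p)$ of rank $r$ has order at most $p^{C(r+m)}$.
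\end{abstract}

\section{Introduction}

Let $G$ be a finite $p$-group of rank $r$, so $r$ is the least number such that every subgroup of $G$ has $r$ generators. A $p$-group $V$ is powerful if $V'\le V^p$ (for $p$ odd) or $V'\le V^4$ (for $p=2$). Lubotzky and Mann \cite{LM} found in $G$ a characteristic powerful subgroup of index at most $p^{r\lceil\log_2r\rceil}$, with an extra factor $2^r$ when $p=2$; see also \cite[Theorem 2.13]{DDMS}. This is the standard way of reducing problems about groups of bounded rank to powerful groups. As far as we know, it has not been decided whether the logarithm is necessary. Our main result shows that it is not.

\begin{theorem}\label{Main}
There is an absolute constant $C$ with the following property. For every prime $p$, every finite $p$-group of rank $r$ has a characteristic subgroup $V$ of index at most $p^{Cr}$ such that $V'\le V^{p^2}$. In particular $V$ is powerful.
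\end{theorem}

The exponent cannot be smaller than linear in $r$. Take the direct product of $k$ non-abelian groups of order $p^3$ and exponent $p$ (dihedral groups if $p=2$). It has rank $2k$, and its powerful subgroups are abelian, so they have index at least $p^k$. Our value of $C$ is very large, and we do not try to optimise it.

Theorem \ref{Main} is deduced from the following bound for linear groups.

\begin{theorem}\label{linear}
There is an absolute constant $C$ with the following property. Let $M$ be an abelian group of order $p^m$ and exponent dividing $p^2$. If $P$ is a $p$-subgroup of $\mathrm{Aut}(M)$ of rank at most $r$, then $|P|\le p^{C(r+m)}$. In particular this holds for $p$-subgroups of $\mathrm{GL}_m(\F_p)$.
\end{theorem}

The logarithm in \cite{LM} is the length of a Frattini series, so it comes from both powers and commutators. Powers are controlled by Lemma \ref{depth}, on groups of class two acting on modules. For abelian groups, statements of this kind are close to Eggert's conjecture \cite{Egg}; see also \cite{HPPS}. To control commutators we need an abelian section of order at least $|P|^{\theta}$, for an absolute $\theta>0$. The existence of such a section is a question of Pyber \cite[Problem 14.76]{Kou}, recalled in \cite{ES}. The best published exponent known to us is of order $1/\log\log|P|$ \cite{Sab}, so we give a complete proof of what we need (Proposition \ref{section}).

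All groups are finite $p$-groups unless stated otherwise. We write $\ell(G)=\log_p|G|$ and $\ell(G:H)=\ell(G)-\ell(H)$, and $\Phi^i(G)$ for the $i$-th term of the Frattini series. Put
\[a(G)=\max_{H\le G}\ell(H/H'),\qquad \rho(G)=\max_{H\le G}\ell(H/H'H^{p^2}).\]
Neither number increases on passing to a section. The derived series shows that
\begin{equation}\label{dyadic}
\ell(G)\le(1+\log_2c)\,a(G)\quad\text{if $G$ has class at most $c$.}
\end{equation}
Operators act on the right. For a set $X$ of operators, $X^k$ is the additive span of the products of $k$ elements of $X$. The results quoted from other papers are stated in Section \ref{quoted}.

\section{Three sources of abelian sections}

The first lemma is Thompson's argument, in the form used in \cite{GSK, Sab}.

\begin{lemma}\label{thompson}
Every group $G$ has a subgroup $A$ of class at most $2$ with $\ell(A/A')=a(G)$. It also has a subgroup $A$ of class at most $2$ and exponent dividing $p^4$ with $A^{p^2}\le A'$ and $\ell(A/A')=\rho(G)$.
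\end{lemma}
\begin{proof}
Let $e=p^2|G|$ in the first case and $e=p^2$ in the second. Choose $A$ minimal among the subgroups which maximise $|A:A'A^e|$. The subgroup $A_1=\{x\in A:x^e\in A'\}$ satisfies $|A_1:A_1'A_1^e|\ge|A_1:A'|=|A:A'A^e|$. Hence $A_1=A$, that is $A^e\le A'$.

Suppose that $\gamma_3(A)\ne1$, and let $N\trianglelefteq A$ have index $p$ in $\gamma_3(A)$. Commutation is a non-zero biadditive map $A\times A'\to\gamma_3(A)/N$. Its kernels $B<A$ and $D<A'$ have equal indices, and $A'\le B$. Work modulo $N$. The three subgroups lemma gives $[B',A]=1$. For $b\in B$ and $y\in A$ we have $y^e\in A'$, so
\[1=[b,y^e]=[b,y]^e[b,y,y]^{\binom e2}=[b,y]^e=[b^e,y].\]
Thus $B'B^e\le D$ and $|B:B'B^e|\ge|A:A'|$, contrary to minimality. So $A$ has class at most $2$. Finally $[x,y]^e=[x^e,y]=1$ for $x,y\in A$, so $A$ has exponent dividing $e^2$.
\end{proof}

For vector spaces, results like the next one are due to Flanders \cite{Fl}; the halving argument is as in \cite{AKZ}.

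\begin{lemma}\label{bilinear}
Let $\beta:X\times Y\to Z$ be a biadditive map of abelian groups, with $\ell(\beta(X,y))\le b$ for all $y\in Y$. Then there are $X_0\le X$ and $W\le Z$ such that $\ell(X:X_0)\le2b$, $\ell(W)\le2b$ and $\beta(X_0,Y)\subseteq W$.
\end{lemma}
\begin{proof}
We may assume that $b>0$ and that $b$ is attained by $f=\beta(\cdot,y_1)$. Put $X_1=\ker f$ and $W_1=f(X)$. Let $g=\beta(\cdot,y)$ for any $y$, and put
\[U=g^{-1}(W_1)=(f+g)^{-1}(W_1),\quad b'=\ell(g(X_1)+W_1:W_1),\quad e=\ell(X:U+X_1).\]
Then $\ell(X:U)=b'+e$ and $\ell(f(U))=b-e$. Therefore
\[2b\ge\ell(g(X))+\ell((f+g)(X))=2\ell(X:U)+\ell(g(U))+\ell((f+g)(U))\ge2b'+b,\]
so $b'\le b/2$. Now apply induction to $X_1\times Y\to Z/W_1$.
\end{proof}

\begin{corollary}\label{classes}
If $H$ has class at most $c$ and its conjugacy classes have size at most $p^b$, then $\ell(H)\le a(H)+4b(c-1)$.
\end{corollary}
\begin{proof}
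For $c\ge2$ apply Lemma \ref{bilinear} to the commutator map $H/H'\times\gamma_{c-1}(H)/\gamma_c(H)\to\gamma_c(H)$. We obtain a section $H_0/W$ of class at most $c-1$ with $\ell(H_0/W)\ge\ell(H)-4b$. Now use induction on $c$.
\end{proof}

\begin{lemma}\label{tail}
If $N$ has class at most $2^h$, then $\ell(\Phi^{h+1}(N))\le2a(N)$.
\end{lemma}
\begin{proof}
Put $\Phi_k=\Phi^{h+k-1}(N)$ for $k\ge1$, and let $X$ be an abelian normal section of $N$. If $I$ is the augmentation ideal of $\F_pN$, then $I^{2^h}$ annihilates $X/pX$ and $\Phi_1\subseteq1+I^{2^h}$. So $\Phi_1$ centralises $X/pX$. For $k\geq 1$, the automorphisms trivial on $X/p^kX$ form an elementary abelian group modulo those trivial on $X/p^{k+1}X$. Hence $\Phi_k$ centralises $X/p^kX$.

We claim that $[W,\Phi_k]\le W^{p^k}$ for every $W\trianglelefteq N$ contained in $\Phi_k$. Let $W_1\trianglelefteq N$ have index $p$ in $W$. By induction $[W_1,\Phi_k]\le W^{p^k}$, so $W/W^{p^k}$ is cyclic over its centre. It is therefore abelian, and the claim follows from the first paragraph.

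Let $k\ge2$. By the claim $\Phi_k$ is powerful, so Lemma \ref{powerful} applies. The set $S_k=\{x\in\Phi_k:x^{p^{k-1}}=1\}$ generates a normal subgroup of exponent dividing $p^k$, which by the claim is central in $\Phi_k$. So the $S_k$ are subgroups, and their product $S$ is abelian. With $r_k=\ell(\Phi_k:\Phi_{k+1})$ we have
\[\ell(S_k:S_k\cap\Phi_{k+1})=\ell(\Phi_k:\Phi_{2k-1})-\ell(\Phi_{k+1}:\Phi_{2k})=r_k-r_{2k-1}.\]
Since $r_2\ge r_3\ge\cdots$, we get $\ell(S)\ge\sum_{k\ge2}(r_k-r_{2k-1})\ge\ell(\Phi_2)/2$.
\end{proof}

\section{Weights and normal subgroups}

In this section we obtain invariant subgroups from the uniqueness of a maximum. This idea comes from Kempf \cite{Ke}; compare also \cite{CD}.

{\bf Definition 1.} Fix $\alpha<1$. A {\em weight} on $G$ is a function $w:G\setminus\{1\}\to[\alpha,1]$ such that every set $G_s=\{1\}\cup\{x:w(x)\ge s\}$ is a normal subgroup. For a continuous increasing function $\psi$ put
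\[E_\psi(w)=\sum_s\psi(s)\,\ell\Big(G_s:\bigcup_{t>s}G_t\Big).\]
This is continuous in $w$. If $\tilde w$ is a second weight, with subgroups $\tilde G_t$, the {\em midpoint} of $w$ and $\tilde w$ is the weight whose $v$-th subgroup is the product of all $G_s\cap\tilde G_t$ with $s,t\in[\alpha,1]$ and $s+t\ge2v$.

\begin{lemma}\label{unique}
Let $\mathcal W$ be a non-empty closed set of weights which contains the midpoint of any two of its elements. If $\psi$ is strictly concave, then $E_\psi$ has a unique maximum point in $\mathcal W$.
\end{lemma}
\begin{proof}
A maximum exists by compactness. Let $w,\tilde w$ be maximum points. There is a finitely supported measure $\mu$ on $[\alpha,1]^2$ with $\mu([s,1]\times[t,1])=\ell(G_s\cap\tilde G_t)$. It is non-negative, since $\ell(XY)+\ell(X\cap Y)=\ell(X)+\ell(Y)$ for normal subgroups $X,Y$.

Let $s_1<s_2<\cdots$ be the values of $w$, and put $t_i=2v-s_i$. The $v$-th subgroup of the midpoint is the product of the groups $G_{s_i}\cap\tilde G_{t_i}$. The $i$-th factor meets the product of the earlier ones in $G_{s_i}\cap\tilde G_{t_{i-1}}$. The corresponding quadrants intersect in the same way, so this subgroup has $\ell=\mu\{s+t\ge2v\}$.

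Thus the value of $E_\psi$ at the midpoint is $\int\psi(\frac{s+t}2)\,d\mu$. By strict concavity $\mu$ is supported on the diagonal. Hence $G_s=G_s\cap\tilde G_s=\tilde G_s$ for all $s$.
\end{proof}

\begin{lemma}\label{normal}
Let $H\le G$ have class at most $c$, and let $0<\delta<1$. Then $G$ has a normal subgroup $N$ of class at most $c/\delta^2$ with $\ell(N)\ge(1-\delta)\ell(H)-2\delta a(G)$.
\end{lemma}
\begin{proof}
Take $\alpha=0$ and $\psi(s)=s/(s+\delta/c)$. Consider the weights with $[G_s,G_t]\le G_{s+t}$ for $s,t\ge0$; they satisfy the hypothesis of Lemma \ref{unique}. Let $\nu(G)$ be the maximum of $E_\psi$ on them.

If $H_1\trianglelefteq H_2$, then the maximum point for $H_1$ is invariant under conjugation by $H_2$. Its extension by zero is therefore admissible for $H_2$, and $\nu(H_1)\le\nu(H_2)$. As $H$ is subnormal, $\nu(H)\le\nu(G)$. The weight equal to $i/c$ on $\gamma_i(H)\setminus\gamma_{i+1}(H)$ shows that $\nu(H)\ge(1-\delta)\ell(H)$.

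Now take the maximum point for $G$, and put $\tau=\delta^2/c$ and $N=G_\tau$. Then $N$ has class at most $1/\tau$. Each $G_s/G_{2s}$ is abelian, so
\[\nu(G)\le\ell(N)+\sum_{i\ge0}\psi(2^{-i}\tau)\,a(G)\le\ell(N)+2\delta a(G).\qedhere\]
\end{proof}

\begin{lemma}\label{descent}
Let $V$ be a space of linear operators on a finite $\F_p$-space, and let $F$ be a finite extension of $\F_p$. Suppose that $V\otimes F$ has an $F$-subspace $U$ of codimension $c$ with $U^k=0$. Then $V$ has a subspace $U_0$ of codimension at most $4(k+1)^2c$ with $U_0^{2k}=0$.
\end{lemma}
\begin{proof}
Take $\alpha=-k$ and $\psi(s)=-(1-s)^2$. Consider the weights on the additive group $V\otimes F$ such that $\sum w(v_i)\le k-1$ whenever $v_1\cdots v_n\ne0$. This set is closed, and by multilinearity it contains midpoints. It contains the weight equal to $1$ on $U$ and to $-k$ elsewhere, for which $E_\psi=-(k+1)^2c\,[F:\F_p]$.

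The maximum point is invariant under $F^\times$ and under the Galois group. So its subgroup of level $1/2$ has the form $U_0\otimes F$. Since $\psi(s)<-1/4$ for $s<1/2$, the codimension of $U_0$ is as stated. Any $2k$ non-zero elements of $U_0$ have total weight at least $k$, so their product is zero.
\end{proof}

\section{Groups of class two acting on modules}

We begin with a variant of Thompson's replacement argument \cite{Th}.

\begin{lemma}\label{pair}
Let a Lie ring $X$ act on an abelian group $M$, and let $M_0\le M$. Then there are a subring $Y$ and a $Y$-submodule $W\le M_0X$ with $M_0Y\subseteq W$ and $\ell(X:Y)\le\ell(W)$. If $X$ has class at most $2$, we can also arrange that $WY^2=0$. The same holds for Lie algebras over a field, with dimension in place of $\ell$.
\end{lemma}
\begin{proof}
Consider the pairs $(Y,W)$ with all the stated properties except $M_0Y\subseteq W$; one such pair is $(X,0)$. Choose a pair with $W$ maximal, and suppose that $mY\not\subseteq W$ for some $m\in M_0$. Put $W_1=W+mY$ and $Y_1=\{y\in Y:my\in W\}$. Then $Y_1$ is a subring and $\ell(Y:Y_1)=\ell(W_1:W)$. For $x\in Y$ and $y\in Y_1$ we have
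\[mxy=(my)x+m[x,y]\in W_1,\]
so $W_1$ is a $Y_1$-submodule. If $X$ has class at most $2$ and $y'\in Y_1$, then
\[mxyy'=(my)xy'+(my')[x,y]\in WY^2=0.\]
So $(Y_1,W_1)$ contradicts the choice of $W$.
\end{proof}

Let a group $H$ of class at most $2$ act on an abelian group $M$. Write $I=I_H$ for the augmentation ideal of $\mathbb ZH$, and $L(H)$ for the least $L$ with $MI^L=0$. Put $M_i=MI^i/MI^{i+1}$ and $\gr M=\bigoplus M_i$. For $x\in H$, the element $x-1$ induces an operator of degree one on $\gr M$. This defines a homomorphism from $H$ onto an additive group $V$ of operators. We have $M_{i+1}=M_iV$, and $V+[V,V]$ is a Lie ring of class at most $2$. If $U\le V$ has preimage $K\le H$, then
\begin{equation}\label{jump}
M_iU^k=0\quad\text{implies}\quad MI^iI_K^k\subseteq MI^{i+k+1}.
\end{equation}

\begin{lemma}\label{depth}
Let $H$ have class at most $2$ and act on an abelian group $M$. For every $s\ge120$ there is $K\le H$ with $L(K)\le s$ and $\ell(H:K)\le140\,\ell(M)/s$.
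\end{lemma}
\begin{proof}
It suffices to show that if $L=L(H)\ge120$, then some $K$ has $L(K)\le0.9L$ and $\ell(H:K)\le14\,\ell(M)/L$. Indeed, we can repeat this while $L>s$ and sum a geometric series.

For some $j\le L/2$ the subquotient $N=M_j\oplus\cdots\oplus M_{j+6}$ of $\gr M$ has $\ell(N)\le14\,\ell(M)/L$. Apply Lemma \ref{pair} to $V+[V,V]$ acting on $N$, with $M_0=N$, and put $U=V\cap Y$. Then $\ell(V:U)\le\ell(N)$, and $M_iU^3=0$ for $j\le i\le j+3$.

Let $T\in U^3$ and $v_1,\ldots,v_4\in V$. Since commutators are central, $[v_1,[v_2,[v_3,[v_4,T]]]]=0$. So $v_1v_2v_3v_4T$ is a combination of products in which at most three of the $v_i$ precede $T$. As $M_{i+4}=M_iV^4$, induction gives $M_iU^3=0$ for all $i\ge j$. By (\ref{jump}), the preimage $K$ of $U$ satisfies
\[L(K)\le j+3\lceil(L-j)/4\rceil\le\tfrac78L+\tfrac94\le0.9L.\qedhere\]
\end{proof}

{\bf Definition 2.} An action of $A$ on a group $E$ has {\em surplus at least $\sigma$} if there are $B\le A$ and $B$-invariant subgroups $U_1\trianglelefteq U\le E$ such that $U/U_1$ is elementary abelian, $B$ centralises $U/U_1$, and $\ell(U/U_1)-\ell(A:B)\ge\sigma$.

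Lemma \ref{depth} alone does not give a positive surplus. We obtain one from a bound on the exponent, using the next lemma.

\begin{lemma}\label{generic}
Let $X$ be a space of commuting operators on a finite-dimensional space $M$ over an algebraically closed field $F$, with $x^e=0$ for all $x\in X$. Let $R$ be the unital algebra generated by $X$, and let $j\geq 1$. Then there is $y\in R$ with $\dim My\le(1-1/e)^j\dim M$ and $\mathrm{Ann}_R(y)^{j+1}X^j=0$.
\end{lemma}
\begin{proof}
Choose $y=y_1\cdots y_j$, with $y_i\in X$, so that $\dim Ry$ is maximal. Each $y_i$ acts on $My_1\cdots y_{i-1}$ with Jordan blocks of size at most $e$. This gives the first assertion.

Put $\mathfrak q=\mathrm{Ann}_R(y)$ and fix $x_1,\ldots,x_j\in X$. For $S\subseteq\{1,\ldots,j\}$ put $y_S=\prod_{i\in S}x_i\prod_{i\notin S}y_i$. We show by induction that $y_S\mathfrak q^{|S|+1}=0$. By maximality, multiplication by $y(\varepsilon)=\prod(y_i+\varepsilon_ix_i)$ has constant rank near $\varepsilon=0$. So each $z\in\mathfrak q$ is the constant term of some $z(\varepsilon)\in R[[\varepsilon_1,\ldots,\varepsilon_j]]$ with $y(\varepsilon)z(\varepsilon)=0$. The coefficient of $\prod_{i\in S}\varepsilon_i$ shows that $y_Sz\in\sum_{T\subsetneq S}y_TR$. Multiplying by $\mathfrak q^{|S|}$ completes the induction.
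\end{proof}

\begin{lemma}\label{small}
For every prime $p$ there is $c_p>0$ with the following property. If $A$ has class at most $2$ and exponent dividing $p^4$, then every action of $A$ on an elementary abelian group $M$ has surplus at least $c_p\ell(M)$.
\end{lemma}
\begin{proof}
Put $e=p^5$, $\epsilon=(1-1/e)^j$ and $k=2(4j+3)^2$, where $j$ is so large that $4480k^4\epsilon\le1/(4k^2)$. We first show that every $H\le A$ with $L(H)>k^2$ has a subgroup $K$ with
\begin{equation}\label{onestep}
L(K)<L(H),\qquad\ell(H:K)\le8k^2\epsilon\,\ell(M).
\end{equation}

Form $\gr M$ and $V$ for $H$, and put $Z=[V,V]$. The elements of $V$ and of $Z$ are induced by elements $x-1$ with $x\in H$, so their $p^4$-th powers vanish. Extend scalars to $\overline{\F}_p$, and denote the resulting spaces by $\bar M,\bar V,\bar Z$. By Jacobson's formula, the $p$-th power of an element of $\bar V$ is a linear combination of $p$-th powers of elements of $V$ and of elements of $Z$. These commute, so $x^e=0$ for all $x\in\bar V\cup\bar Z$.

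Take $y$ from Lemma \ref{generic} for $X=\bar Z$. Then $\bar My$ is a submodule. Lemma \ref{pair} gives a subalgebra $Y$ of $\bar V+\bar Z$, of codimension at most $\epsilon\ell(M)$, with $yY^3=0$. Put $Z_1=\bar Z\cap Y$ and $U=\bar V\cap Y$. Then $Z_1^{4j+3}=0$ and $[U,U]\subseteq Z_1$.

So $U$ acts by commuting operators on $M''=\bigoplus_i\bar MZ_1^i/\bar MZ_1^{i+1}$. Apply Lemmas \ref{generic} and \ref{pair} in the same way to this action. We get $U_1\le U$, of codimension at most $\epsilon\ell(M)$, with $M''U_1^{4j+3}=0$. Hence $U_1^{k/2}=0$. The space $U_1$ is defined over a finite field, so Lemma \ref{descent} gives $U_0\le V$ of codimension at most $8k^2\epsilon\,\ell(M)$ with $U_0^k=0$. By (\ref{jump}) its preimage has $L(K)\le k\lceil L(H)/(k+1)\rceil<L(H)$. This proves (\ref{onestep}).

Now apply Lemma \ref{depth} to $A$ with $s=560k^2$, and then apply (\ref{onestep}) at most $s$ times. We obtain $B\le A$ with $L(B)\le k^2$ and $\ell(A:B)\le\ell(M)/(2k^2)$. Some factor $MI_B^i/MI_B^{i+1}$ has $\ell\ge\ell(M)/k^2$. So we can take $c_p=1/(2k^2)$.
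\end{proof}

\section{Actions for large primes}

The constant $c_p$ depends on $p$, so for large primes we use a different argument. The filtration in the next proof is a form of the monodromy filtration \cite{De}.

\begin{lemma}\label{monodromy}
Let $\mathfrak e$ be a Lie ring of $p$-power order, and let $D$ be a derivation with $D^m=0$, where $p>2m$. Then $\mathfrak e$ has a subring $W_1$ of class at most $m$ with $\ell(W_1)\ge\ell(\im D)/2$.
\end{lemma}
\begin{proof}
The map $\exp(D/s)$ is an automorphism of $\mathfrak e[s,s^{-1}]$. Put
\[W_k=\{x(0):x\in\mathfrak e[s],\ x\exp(D/s)\in s^k\mathfrak e[s]\}.\]
This is a decreasing chain of additive subgroups, and $[W_k,W_l]\subseteq W_{k+l}$. Applying $\exp(-D/s)$ shows that $W_m=0$. So $W_1$ is a subring of class at most $m$.

We claim that $W_1\supseteq\im D^j\cap\ker D^j$ for $1\le j<m$. Let $vD^{2j}=0$, and put
\[P(z)=\sum_{i=0}^j(-1)^i\binom ji(2j-1-i)!\,z^i.\]
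For $j\le k\le2j-1$, the coefficient of $z^k$ in $P(z)e^z$ is a $j$-th difference of a polynomial of degree $2j-1-k<j$, so it is zero. Hence $x=s^jvP(D/s)$ satisfies $x\exp(D/s)\in s\,\mathfrak e[s]$. As $x(0)=\pm(j-1)!\,vD^j$, the claim follows.

Put $r_i=\ell(\im D^i)$, so that $\ell(\im D^j\cap\ker D^i)=r_j-r_{i+j}$. The $j$-th subgroup in the claim therefore has $\ell=r_{2j-1}-r_{2j}$ modulo $\ker D^{j-1}$, which contains all the earlier ones. The differences $r_i-r_{i+1}$ do not increase, so $\ell(W_1)\ge\sum_{j\ge1}(r_{2j-1}-r_{2j})\ge r_1/2$.
\end{proof}

\begin{lemma}\label{large}
Let $E$ have class less than $p$, with $a(E)\le u$. Let $A$ have class at most $2$ and act on $E$, preserving a normal series with $k$ elementary abelian factors. If $m\ge120$ and $p>2m$, then the action has surplus at least
\[\frac{\ell(E)-12u(1+\log_2m)}k-\frac{140\,\ell(E)}m.\]
\end{lemma}
\begin{proof}
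Let $\mathfrak e$ be the Lie ring of $E$ (Lemma \ref{lazard}). By Lemma \ref{depth} there is $A_1\le A$ with $\mathfrak eI_{A_1}^m=0$ and $\ell(A:A_1)\le140\,\ell(E)/m$. The logarithms of the automorphisms induced by $A_1$ form a Lie ring $\mathfrak a$ of operators.

Each $D=\log g\in\mathfrak a$ is a derivation. Indeed, both sides of $[x,y]g^n=[xg^n,yg^n]$ are polynomials in $n$ of degree less than $p$, and we can compare their linear terms. By Lemma \ref{monodromy} and (\ref{dyadic}) we have $\ell(\im D)\le b$, where $b=2u(1+\log_2m)$. Lemma \ref{bilinear} now gives additive subgroups $X_0,W\le\mathfrak e$ with $X_0\mathfrak a\subseteq W$ and $\ell(X_0)-2\ell(W)\ge\ell(E)-6b$.

Intersect $X_0$ and $W$ with the given series. In some factor $M$ we obtain subgroups $M_0$ and $W_M$ with
\[M_0\mathfrak a\subseteq W_M,\qquad\ell(M_0)-2\ell(W_M)\ge(\ell(E)-6b)/k.\]
By Lemma \ref{pair} there are a subring $\mathfrak b\le\mathfrak a$ with $\ell(\mathfrak a:\mathfrak b)\le\ell(W_M)$ and a $\mathfrak b$-submodule $W_0\le W_M$ containing $M_0\mathfrak b$. The preimage of $\exp\mathfrak b$ in $A_1$ centralises $(M_0+W_0)/W_0$, and this gives the stated surplus.
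\end{proof}

\section{Abelian sections of arbitrary groups}

For an integer $q\ge2^{10}$ put
\[t=q^2,\qquad J=t^{32t},\qquad d=1+\lceil\log_2J\rceil,\qquad\Delta=4Jd^2+d.\]
Notice that $q\le d=O(q^2\log q)$.

\begin{lemma}\label{step}
For each prime $p$ one can choose $q$, bounded independently of $p$, so that the following holds. Let $u\ge1$. Suppose that $a(G)\le u$, and that $a(G/N)\ge u/3$ for every $N\trianglelefteq G$ with $\ell(N)<tu$. Then $G$ has a section $S$ with
\[\ell(S)\ge\ell(G)-\Delta u,\qquad\rho(S)\le\rho(G)-u/q.\]
\end{lemma}
\begin{proof}
{\bf Part 1.} We find $N\trianglelefteq G$ of class at most $J$ with $\ell(N)\ge tu$.

Let $N_0\trianglelefteq G$ have class at most $c$, where $c\ge1$, and let $\ell(N_0)<tu$. By Lemma \ref{thompson}, $G/N_0$ has a subgroup of class at most $2$ with $\ell\ge u/3$. It acts on the direct sum of the lower central factors of $N_0$. Lemma \ref{depth} with $s=1680t$ gives $H\ge N_0$ of class at most $2+sc$ with $\ell(H)\ge\ell(N_0)+u/4$. Lemma \ref{normal} with $\delta=1/(16t)$ then gives $N_1\trianglelefteq G$ of class at most $t^4c$ with $\ell(N_1)\ge\ell(N_0)+u/8$.

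Starting from the trivial group, we reach $N$ in at most $8t$ steps. By (\ref{dyadic}) we have $\ell(N)\le du$.

{\bf Part 2.} We find $K\le G$ with $\ell(G:K)\le4Jd^2u$ and $\ell(K\cap N)\le2u$.

Put $b=u/(4J)$ and start with $K=G$. If some element has more than $p^b$ conjugates in $K\cap N$, replace $K$ by the centraliser of this element in $K$. This lowers $\ell(K\cap N)$ by more than $b$, and it lowers $\ell(K)$ by at most $du$. So the process stops after at most $4Jd$ steps. Corollary \ref{classes} then gives $\ell(K\cap N)\le2u$.

{\bf Part 3.} We choose the section.

By Lemma \ref{tail}, $\ell(N/\Phi^d(N))\ge(t-2)u$. Refine the Frattini series of $N/\Phi^d(N)$ to a series of normal subgroups of $G$ with factors of order $p$. Cut it into $q$ consecutive segments, each with $\ell\ge qu/2$. Fewer than half of the segments contribute more than $4u/q$ to $\ell(K\cap N)$. Fewer than half meet more than $4d/q$ Frattini factors, since these numbers add up to at most $d+q\le2d$.

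Let $E=P/Q$ be a segment of neither kind, and put $S=KQ/Q$. Then
\[\ell(S)\ge\ell(G)-\Delta u,\qquad\ell(S\cap E)\le4u/q,\qquad qu/2\le\ell(E)\le du.\]
Moreover $E$ has a $G$-invariant series with at most $4d/q$ elementary abelian factors. By Lemma \ref{thompson} there is $A\le S$, of class at most $2$ and exponent dividing $p^4$, with $A^{p^2}\le A'$ and $\ell(A/A')=\rho(S)$.

{\bf Part 4.} We choose $q$ so that the action of $A$ on $E$ has surplus at least $5u/q$.

Put $m=140qd$. Fix a value $q_0$ of $q$ for which $48(1+\log_2m)\le q$ and $96d\le q^3$, and let $p_0$ be the corresponding value of $\max(J,2m)$. For $p>p_0$ take $q=q_0$. Lemma \ref{large} gives surplus at least
\[\frac{qu/4}{4d/q}-\frac uq\ge\frac{5u}q.\]
For each of the finitely many $p\le p_0$, choose $q$ with $c_pq^3\ge40d$. Some factor in the series of $E$ has $\ell\ge tu/(8d)$, so Lemma \ref{small} gives surplus at least $5u/q$.

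{\bf Part 5.} Let $B,U,U_1$ be as in Definition 2, and put $H=BU\le G/Q$. Modulo $U_1$, the group $U$ is central in $H$ and has exponent dividing $p$. Hence $H'H^{p^2}\le B'B^{p^2}U_1$, where $B'B^{p^2}\le A'$. Therefore
\begin{align*}
\rho(G)&\ge\ell(B)+\ell(U)-\ell(B\cap U)-\ell(A')-\ell(U_1)\\
&=\rho(S)+\ell(U/U_1)-\ell(A:B)-\ell(B\cap U)\ \ge\ \rho(S)+5u/q-4u/q.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{section}
There is an absolute constant $\theta>0$ such that $a(G)\ge\theta\,\ell(G)$ for every prime $p$ and every finite $p$-group $G$.
\end{proposition}
\begin{proof}
Choose $\theta\le1/6$ with $\theta(q\Delta+t)\le1/2$ for all the values of $q$ used in Lemma \ref{step}. Let $G$ be a counterexample of least order, and put $u=\theta\ell(G)$. Then $1\le a(G)<u$. Every non-trivial section $S$ has a subgroup of index $p$, so minimality gives $a(S)\ge\theta(\ell(S)-1)$. In particular $a(S)\ge u/3$ whenever $\ell(S)\ge\ell(G)/2$.

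Since $(q\Delta+t)u\le\ell(G)/2$, we can apply Lemma \ref{step} $q$ times in succession, with the same $u$. The last section has $\rho\le\rho(G)-u\le a(G)-u<0$, which is impossible.
\end{proof}

\section{Linear groups and powerful subgroups}

{\bf Proof of Theorem \ref{linear}.} By Lemma \ref{thompson} there is $A\le P$ of class at most $2$ with $\ell(A/A')=a(P)$. Lemma \ref{depth} with $s=140$ gives $K\le A$ with $\ell(A:K)\le m$ and $MI_K^{140}=0$. Let $x\in K$. Since $p^8\ge140$, the element $x^{p^8}$ acts trivially on $M/pM$. Since $p^2M=0$, it follows that $x^{p^9}=1$.

So the abelian group $KA'/A'$ has at most $r$ generators and exponent dividing $p^9$. Hence $a(P)\le m+9r$, and Proposition \ref{section} gives
\begin{equation}\label{order}
\ell(P)\le(m+9r)/\theta.
\end{equation}
This proves the theorem.\hfill$\square$

\medskip
{\bf Proof of Theorem \ref{Main}.} Let $G$ have rank $r$. Choose $V$ maximal among the characteristic subgroups satisfying $V'\le V^{p^2}$. Put $M=V/V^{p^2}$ and $D=C_G(M)$. Then $M$ is abelian and $\ell(M)\le2r$. The group $G/D$ acts faithfully on $M$, so $\ell(G:D)\le11r/\theta$ by (\ref{order}).

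It remains to bound $\ell(D:V)$. We use bars for images modulo $V^{p^2}$. If $W\ge V$ is characteristic in $G$ and $\bar W$ is abelian, then $W'\le V^{p^2}\le W^{p^2}$, so $W=V$. Applied to the centre of $\bar D$, this gives $Z(\bar D)=\bar V$.

The second centre $Z_2(\bar D)$ centralises $\bar D'\bar V$. So $Z_2(\bar D)\cap\bar D'\bar V$ is abelian, and it too equals $\bar V$. Thus the normal subgroup $\bar D'\bar V/\bar V$ meets the centre of $\bar D/\bar V$ trivially, and so $\bar D'\le\bar V$.

Now $[x^{p^2},y]=[x,y]^{p^2}=1$ for $x,y\in\bar D$. Hence $D/V$ is abelian of exponent dividing $p^2$, and $\ell(D:V)\le2r$. Altogether $\ell(G:V)\le(2+11/\theta)r$.\hfill$\square$

\begin{corollary}
Let $C$ be as in Theorem \ref{Main}.
\begin{enumerate}
\item A finite $p$-group of rank $r$ and exponent $p^e$ has order at most $p^{(e+C)r}$.
\item A pro-$p$ group of rank $r$ has an open characteristic powerful subgroup of index at most $p^{Cr}$.
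\end{enumerate}
\end{corollary}
\begin{proof}
For (1), the subgroup $V$ is a product of at most $r$ cyclic groups, by Lemma \ref{powerful}. For (2), apply Theorem \ref{Main} to each $G/\Phi^i(G)$. There are only finitely many open subgroups of index at most $p^{Cr}$, so the same preimage $V$ occurs for infinitely many $i$. Then $V'$ lies in the closure of $V^{p^2}$.
\end{proof}

\section{Results quoted from other papers}\label{quoted}

Part (1) of the first lemma is in \cite[Chapter 2]{DDMS}, and parts (2) and (3) are in \cite{FA}.

\begin{lemma}\label{powerful}
Let $G$ be a powerful finite $p$-group, and let $i\ge0$.
\begin{enumerate}
\item The subgroup $\Phi^i(G)=G^{p^i}$ is powerful, and the indices $|\Phi^i(G):\Phi^{i+1}(G)|$ do not increase with $i$. If $G$ has $r$ generators, then it is a product of $r$ cyclic subgroups.
\item The elements of order dividing $p^i$ generate a subgroup of exponent dividing $p^{i+1}$.
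\item The number of elements of order dividing $p^i$ is $|G:G^{p^i}|$.
\end{enumerate}
\end{lemma}

The second lemma is the Lazard correspondence; see \cite[Chapters 9 and 10]{Kh}.

\begin{lemma}\label{lazard}
A finite $p$-group of class less than $p$ carries a Lie ring structure with the same automorphisms. Subgroups are the same as subrings and have the same class. Normal subgroups are the same as ideals, and on abelian sections the group operation is the addition. If $R$ is an associative ring of $p$-power order with $R^p=0$, then the Lie ring of the group $1+R$ is identified with $R$ by the logarithm.
\end{lemma}

\end{document}
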